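\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ba}{\mathbf{a}}

\title[Three sensors]{Three sensors determine a negatively curved manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gel'fand's inverse problem asks whether a Riemannian manifold can be recovered from its Laplace eigenvalues and the values of its eigenfunctions on an observation set. Known uniqueness theorems require this set to be open or to be a hypersurface, and the general stability estimates are doubly logarithmic. We prove that in negative curvature three points are enough. For every closed negatively curved manifold and almost every triple of points, the three signals exchanged between these points determine the manifold among all closed negatively curved manifolds. Under smooth a priori bounds the determination is H\"older stable, with an exponent that depends only on the dimension. A single signal already determines the manifold locally.
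\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gel'fand's problem}

All manifolds in this article are smooth, closed, connected and of dimension at least $2$. Given such a Riemannian manifold $(M,g)$ of dimension $n$, let $(\phi_j)_{j\geq1}$ be a real orthonormal basis of eigenfunctions, with $\Delta_g\phi_j=\la_j^2\phi_j$ and $0=\la_1<\la_2\leq\cdots$.

\begin{definition}[Signal]
The \emph{signal} between $x,y\in M$ is the measure
\[
\nu^g_{x,y}:=\sum_{j\geq1}\phi_j(x)\phi_j(y)\,\delta_{\la_j}.
\]
\end{definition}

The signal is equivalent to the heat kernel at $(x,y)$, viewed as a function of time. It is also equivalent to the distribution $t\mapsto\cos(t\sqrt{\Delta_g})(x,y)$, which is what a sensor at $y$ records after an impulse at $x$. The following is the version for closed manifolds of a problem of Gel'fand \cite{Gel57}.

\begin{question}\label{q}
Let $F\subset M$, and let $\iota:F\to M'$ be a map to another manifold $(M',g')$ such that $\nu^g_{x,y}=\nu^{g'}_{\iota(x),\iota(y)}$ for all $x,y\in F$. Does $\iota$ extend to an isometry? If the signals are only close, how close are the metrics?
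\end{question}

The eigenvalues alone do not determine the manifold, even among hyperbolic surfaces \cite{Vig80,Sun85}. The question is therefore how large $F$ has to be.

\subsection{Observation on large sets}

The boundary control method of Belishev and Kurylev \cite{BK92}, together with Tataru's unique continuation theorem \cite{Tat95}, gives uniqueness when $F$ is open; see \cite{KKL01,HLOS18}. Observations on hypersurfaces are treated in \cite{KKL08}. The number of sources can be reduced to a single specially designed one \cite{HLO12}, but the response is then recorded on the whole boundary of a domain. Data at one point were considered by Wyman and Xi \cite{WX23}, who ask to locate the point on a known manifold. We are not aware of any uniqueness theorem for an unknown smooth metric with $F$ finite.

As for stability, the best general estimates are due to Bosi--Kurylev--Lassas \cite{BKL22} for open sets and to Burago--Ivanov--Lassas--Lu \cite{BILL25} for boundary data. An error $\eps$ in the data leads there to an error $(\log\log\frac1\eps)^{-c}$ on the manifold. H\"older estimates are known for boundary data under geometric assumptions such as simplicity \cite{SU05} or a convex foliation \cite{SUV16}. In the presence of hyperbolic trapping, Arnaiz and Guillarmou \cite{AG23} obtain them for a potential or a conformal factor. None of these covers an unknown metric on a closed manifold observed on a small set.

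\subsection{Observation at finitely many points}

We answer both parts of Question \ref{q} in negative curvature, with $F$ reduced to three points. No genericity is assumed on the metric.

\begin{theorem}\label{thm:main}
Let $(M,g)$ have negative sectional curvature. There is a set $\mc{G}\subset M^3$ of full measure such that the following holds for all $(x_1,x_2,x_3)\in\mc{G}$. If $(M',g')$ has negative sectional curvature and $x_1',x_2',x_3'\in M'$ satisfy
\begin{equation}\label{eq:same}
\nu^g_{x_i,x_j}=\nu^{g'}_{x_i',x_j'},\qquad 1\leq i<j\leq3,
\end{equation}
then there is an isometry $(M,g)\to(M',g')$ sending each $x_i$ to $x_i'$.
\end{theorem}

Some triples do have to be excluded.

\begin{example}
Let $O$ be a hyperbolic torus with four cone points of angle $\pi$ and no non-trivial isometry. Let $M,M'$ be two of its four double covers branched at all the cone points. These are smooth hyperbolic surfaces. Eigenfunctions that are odd under the deck involution vanish at the branch points, and even ones come from $O$. So $M$ and $M'$ have the same signals between branch points. An isometry matching two branch points would conjugate the involutions, hence descend to the identity of $O$. This is impossible since the covers are different.
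\end{example}

We measure errors in the weak norm
\[
\|\nu\|_*:=\sup\Big\{\Big|\int f\,d\nu\Big|\ :\ f\in C^1([0,\infty)),\ |f(\la)|+|f'(\la)|\leq(1+\la)^{-4n}\Big\},
\]
and we set
\[
\alpha:=\frac1{8n+2}.
\]
A family of $n$-manifolds is called \emph{bounded} if, uniformly over the family, the sectional curvature is at most a negative constant, the injectivity radius is bounded below, and the diameter and each $|\nabla^k\mathrm{Rm}|$, $k\geq0$, are bounded above.

\begin{theorem}\label{thm:stab}
Let $(M,g)$ and $(x_1,x_2,x_3)\in\mc{G}$ be as in Theorem \ref{thm:main}, let $\mc{K}$ be a bounded family and let $k\in\mathbb{N}$. There is $\eps_0>0$ with the following property. If $(M',g')\in\mc{K}$, $x_1',x_2',x_3'\in M'$ and
\[
\eps:=\max_{i<j}\|\nu^g_{x_i,x_j}-\nu^{g'}_{x_i',x_j'}\|_*\leq\eps_0,
\]
then there is a diffeomorphism $\psi:M\to M'$ such that $\|\psi^*g'-g\|_{C^k}\leq\eps^\alpha$.
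\end{theorem}

\begin{corollary}\label{cor:finite}
In the setting of Theorem \ref{thm:stab}, there are $C,\eps_1>0$ such that the following holds for $\eps\leq\eps_1$. If, for some orthonormal eigenbases,
\[
|\la_j-\la_j'|\leq\eps,\qquad|\phi_j(x_i)-\phi_j'(x_i')|\leq\eps\qquad(j\leq1/\eps,\ i=1,2,3),
\]
then $\|\psi^*g'-g\|_{C^k}\leq C\eps^\alpha$ for some diffeomorphism $\psi:M\to M'$.
\end{corollary}

Every non-empty open set contains a triple of $\mc{G}$. In negative curvature, Gel'fand's problem is thus H\"older stable for any open observation set, even if many geodesics never meet it. The estimates of \cite{BKL22} remain more general in other respects: they need no sign condition and little regularity, and their constants are uniform, whereas $\eps_0$ depends on $(M,g)$. We do not know whether two points suffice in Theorem \ref{thm:main}, or whether the assumption on $g'$ can be dropped.

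Both theorems rest on a local result for one signal. For $x\neq y$, let $\mc{L}(g,x,y)$ be the set of lengths of the geodesic arcs from $x$ to $y$, without multiplicities. We call $(g,x,y)$ \emph{separated} if $x\neq y$ and there is $B>0$ such that
\begin{equation}\label{eq:sep}
|\ell-\ell'|\geq B^{-1}e^{-B\ell}\qquad\text{for all distinct }\ell,\ell'\in\mc{L}(g,x,y).
\end{equation}
In negative curvature this holds for every $x$ and almost every $y$, by Lemma \ref{lem:sep}.

\begin{theorem}\label{thm:local}
Let $(M,g_0)$ be negatively curved, let $(g_0,x,y)$ be separated and let $k\in\mathbb{N}$. There are $N'\in\mathbb{N}$ and $\delta>0$ such that the following holds. If $g$ is a smooth metric and $x',y'\in M$ satisfy $\|g-g_0\|_{C^{N'}}+d(x,x')+d(y,y')<\delta$, then there is a diffeomorphism $\psi$ of $M$ with
\[
\|\psi^*g-g_0\|_{C^k}+d(x,\psi^{-1}x')+d(y,\psi^{-1}y')\leq\|\nu^g_{x',y'}-\nu^{g_0}_{x,y}\|_*^\alpha .
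\]
If $\mc{L}(g,x',y')\subset\mc{L}(g_0,x,y)$, then the left-hand side can be made equal to $0$.
\end{theorem}

The closest earlier result is due to DeWitt, Durham, Marshall Reber and O'Hare \cite{DDRO26}. They prove that the lengths of \emph{closed} geodesics determine a negatively curved metric locally, provided these lengths are exponentially separated. The use of separation to recover a marking is taken from their work. For closed geodesics separation is a restriction on the metric: see \cite{DJ16} for its generic failure and \cite{DK26} for prevalence results. For arcs it is obtained by moving a sensor, which is why our results hold for all negatively curved metrics.

\subsection{Unlabelled arrivals. Idea of proof}

The singularities of a signal give the lengths of the arcs from $x$ to $y$, but not their homotopy classes. When the metric is perturbed, long arcs exchange their order of arrival, so that these data cannot be linearized uniformly.

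We deal with this using the key idea of the work of Ceki\'c, Guillarmou and Lefeuvre on lens rigidity \cite{CGL22}. They observe that unmarked data do have a second order Taylor expansion once they are multiplied by $e^{-z\ell}$, where $\ell$ is the length and $\Re z$ is large. They then reach $z=0$ by complex interpolation. For a perturbation of size $\rho$ which preserves the data, the linearized data are found to be $\mc{O}(\rho^{1+\mu})$ for some $\mu>0$, and this suffices for rigidity.

In \cite{CGL22}, the second bound needed for the interpolation comes from the escape of geodesics through the boundary. Nothing escapes from a closed manifold. We interpolate instead a Poincar\'e series, essentially of the form
\[
\sum_{\gamma}w_\gamma\,e^{-z\ell_\gamma}\Big(\int_\gamma f\Big)^2,
\]
where $\gamma$ runs over the arcs, $w_\gamma>0$, and $f$ is the linearized perturbation. It is $\mc{O}(\rho^4)$ for large $\Re z$. It continues meromorphically, by an argument modelled on Dang--Rivi\`ere \cite{DR24}, and its polar part at $z=0$ contains the variance of $f$. The variance in turn controls the metric.

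The passage from local to global is where three points are used. Condition \eqref{eq:sep} only involves the signal, so Theorem \ref{thm:local} also applies near every competitor. Each pair of sensors thus leaves countably many candidates for $(M',g')$. A candidate compatible with the three pairs cannot depend on any of the three points. Hence a failure of Theorem \ref{thm:main} would produce one manifold $(M',g')$ which matches a set of triples of positive measure. A variant of the boundary control method shows that this manifold is $(M,g)$.

\section{Geometric and dynamical preliminaries}

In Sections 2 to 4 we fix a negatively curved manifold $(M,g_0)$ and two points $x\neq y$. Constants may depend on these data and change from line to line.

\subsection{Arcs and their lengths}

An \emph{arc} is a unit speed $g_0$-geodesic from $x$ to $y$. Each homotopy class of paths from $x$ to $y$ contains exactly one arc $\gamma$, which minimizes length in its class. We write $\ell_\gamma$ for its length and $v_\gamma\in S_xM$, $v^+_\gamma\in S_yM$ for its initial and final velocities. For $f\in C^\infty(SM)$ we set $\int_\gamma f:=\int_0^{\ell_\gamma}f(\gamma(t),\dot\gamma(t))\,dt$. A symmetric $m$-tensor $h$ defines the function $\pi_m^*h(v):=h(v,\dots,v)$ on $SM$.

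There are at most $Ce^{CT}$ arcs of length $\leq T$. The pairs $(v_\gamma,v^+_\gamma)$ are dense in $S_xM\times S_yM$, because cocompact groups satisfy the duality condition \cite[\S1.9]{Ebe96}. In particular,
\begin{equation}\label{eq:span}
\text{the vectors }(-v_\gamma,v^+_\gamma)\text{ span }T_xM\oplus T_yM.
\end{equation}
These vectors are the gradients of the lengths $\ell_\gamma$ with respect to $(x,y)$.

Consider a perturbation
\begin{equation}\label{eq:pert}
g=g_0+h,\quad x'=\exp_x\xi,\quad y'=\exp_y\zeta,\qquad\rho:=\|h\|_{C^N}+|\xi|+|\zeta|,
\end{equation}
where $N\geq4$ and $\rho$ is small. Let $\ell'_\gamma$ be the length of the $g$-geodesic from $x'$ to $y'$ in the class obtained from $\gamma$ by adding short segments at both ends.

\begin{lemma}\label{lem:taylor}
For every arc $\gamma$, we have $|\ell'_\gamma-\ell_\gamma|\leq C\rho\ell_\gamma$ and
\[
\Big|\ell'_\gamma-\ell_\gamma-\frac12\int_\gamma\pi_2^*h-\langle\zeta,v^+_\gamma\rangle+\langle\xi,v_\gamma\rangle\Big|\leq Ce^{C\ell_\gamma}\rho^2.
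\]
\end{lemma}

\begin{proof}
The first bound holds because both geodesics minimize length in their class, and $\ell_\gamma\geq d(x,y)>0$.

For the second, put $g_s=g_0+sh$, $x_s=\exp_x(s\xi)$ and $y_s=\exp_y(s\zeta)$ for $s\in[0,1]$. The corresponding geodesic has length $|V_s|_{g_s}$, where $V_s$ solves $\exp^{g_s}_{x_s}V_s=y_s$. Since $g_s$ is negatively curved, the inverse of $d\exp^{g_s}_{x_s}$ has norm at most $1$. By Gr\"onwall's lemma, the derivatives of order at most two of $(s,V)\mapsto\exp^{g_s}_{x_s}V$ are $\mc{O}(e^{C|V|})$, and each derivative in $s$ gains a factor $\rho$. Differentiating the equation twice gives $|\partial_s^2|V_s|_{g_s}|\leq Ce^{C\ell_\gamma}\rho^2$. The derivative at $s=0$ is given by the first variation formula.
\end{proof}

\subsection{Separation of lengths}

\begin{lemma}\label{lem:sep}
For every $x\in M$ and almost every $y\in M$, the triple $(g_0,x,y)$ is separated.
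\end{lemma}

\begin{proof}
Let $K$ be a small closed ball in the universal cover containing no lift of $x$. It suffices to treat almost every $y\in K$. Let $-b^2$ be a lower bound for the curvature and let $r_0$ be the least distance between two lifts of $x$. Take two such lifts $p\neq p'$ within distance $T$ of $K$, and set $u:=d(p,\cdot)-d(p',\cdot)$. Its Hessian is bounded near $K$, uniformly in $p,p'$.

Suppose that $|u(y)|\leq r_0/2$. The geodesics from $y$ through $p$ and through $p'$ are then at least $r_0/2$ apart at time $d(y,p)$. By Rauch's theorem they make an angle at least $ce^{-bT}$ at $y$, so $|\nabla u(y)|\geq ce^{-bT}$.

Cover $K$ by $Ce^{nbT}$ coordinate balls of radius $c'e^{-bT}$, with $c'$ small. On each ball that meets $\{|u|\leq r_0/2\}$, some fixed directional derivative of $u$ is at least $c''e^{-bT}$. Fubini's theorem gives
\[
\mathrm{vol}\big(K\cap\{|u|\leq\delta\}\big)\leq C\delta e^{2bT},\qquad\delta\leq r_0/2.
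\]
There are at most $Ce^{2(n-1)bT}$ pairs $(p,p')$. Take $\delta=e^{-BT}$ with $B>2nb$ and $T\in\mathbb{N}$. By the Borel--Cantelli lemma, for almost every $y$ and all large $T$, the lengths not exceeding $T$ are $e^{-BT}$-separated. This implies \eqref{eq:sep} with a larger $B$.
\end{proof}

\subsection{Arrival times}

\begin{lemma}\label{lem:wave}
\textup{(1)} Among negatively curved manifolds, a signal between distinct points determines the dimension and the set of lengths $\mc{L}$. It is not the signal between a point and itself.

\textup{(2)} In \eqref{eq:pert}, let $N$ be large and $\rho$ small, and set $\eps:=\|\nu^g_{x',y'}-\nu^{g_0}_{x,y}\|_*$. Then each $\ell\in\mc{L}(g,x',y')$ lies within $Ce^{C\ell}\eps^{2\alpha}$ of $\mc{L}(g_0,x,y)$.
\end{lemma}

\begin{proof}
Let $Y_a(t)=t_+^{a-1}/\Gamma(a)$, so that $Y_0=\delta_0$, $Y_a'=Y_{a-1}$ and $Y_a*Y_b=Y_{a+b}$. We use the Hadamard parametrix on the universal cover \cite{Ber77,Sog14}. For $J$ large, $t>0$ and $d=d(p,q)$,
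\[
\frac{\sin(t\sqrt\Delta)}{\sqrt\Delta}(p,q)=\sum_{j=0}^Ju_j(p,q)\,Y_{j-\frac{n-3}2}(t^2-d^2)+r(t,p,q).
\]
Here $u_0\geq C^{-1}e^{-Cd}$ and $|u_j|\leq Ce^{Cd}$. The remainder vanishes for $t<d$ and satisfies $|r|+|\partial_tr|\leq Ce^{Ct}$. The constants are uniform for metrics in a $C^N$-neighbourhood of $g_0$, if $N$ is large.

For $d$ bounded below, write $Y_a(t^2-d^2)=(t+d)^{a-1}Y_a(t-d)$ and expand the first factor at $t=d$. After one derivative in $t$, the kernel becomes a finite sum $\sum_{j\geq0}c_jY_{j-(n-1)/2}(t-d)$ plus a function which is $\mc{O}(e^{Ct})$. The coefficients are $\mc{O}(e^{Cd})$, and $c_0=(2d)^{-(n-1)/2}u_0$. Now sum over the lifts of $y$. With $w(t):=\cos(t\sqrt{\Delta_{g_0}})(x,y)$, which vanishes for $|t|<d(x,y)$, we obtain
\begin{equation}\label{eq:W}
W:=Y_{\frac{n-1}2}*(\mathbf{1}_{t>0}w)=\sum_\gamma c_\gamma\delta_{\ell_\gamma}+b(t),\qquad c_\gamma\geq C^{-1}e^{-C\ell_\gamma},\quad|b(t)|\leq Ce^{Ct}.
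\end{equation}

(1) The set $\mc{L}$ is the set of atoms of $W$. If $n$ is replaced by a larger integer in the definition of $W$, the result is a locally integrable function. Hence $w$ determines $n$, and then $\mc{L}$. The wave kernel between a point and itself does not vanish near $t=0$.

(2) The case $\eps=0$ follows from (1). If $\eps\geq1$ the claim is trivial, since $\mc{L}(g_0,x,y)$ contains $d(x,y)$. Otherwise put $\delta:=\eps^{2\alpha}=\eps^{1/(4n+1)}$ and $\chi_\delta(t):=\chi((t-\ell)/\delta)$, where $0\leq\chi\in C_c^\infty((-1,1))$ and $\chi(0)=1$. Let $w',W'$ be associated with $(g,x',y')$.

Since $w$ and $w'$ vanish near $0$, we have $\langle W'-W,\chi_\delta\rangle=\langle w'-w,\varphi\rangle$, where
\[
\varphi(t):=\vartheta(t)\int Y_{\frac{n-1}2}(\tau)\chi_\delta(t+\tau)\,d\tau .
\]
Here $\vartheta$ is a fixed smooth function, equal to $0$ for $t\leq0$ and to $1$ for $t\geq d(x,y)/2$. The function $\varphi$ is supported in $[0,\ell+1]$ and $\|\varphi\|_{C^{4n}}\leq Ce^{C\ell}\delta^{-4n}$. Integrating the cosine transform of $\varphi$ against the signals yields
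\[
|\langle W'-W,\chi_\delta\rangle|\leq Ce^{C\ell}\delta^{-4n}\eps=Ce^{C\ell}\delta .
\]
If $\mc{L}(g_0,x,y)$ meets $[\ell-\delta,\ell+\delta]$, we are done. If not, \eqref{eq:W} and the positivity of all the atoms of $W'$ give $C^{-1}e^{-C\ell}\leq Ce^{C\ell}\delta$. Thus $1\leq Ce^{C\ell}\delta$, and the claim follows again from $d(x,y)\in\mc{L}(g_0,x,y)$.
\end{proof}

\subsection{The resolvent}\label{ss:res}

Let $\varphi_t$ be the geodesic flow of $g_0$ on $SM$, let $X$ be its generator, and write $e^{-tX}u=u\circ\varphi_{-t}$. We use the Liouville probability measure to define the bilinear pairing $\langle\cdot,\cdot\rangle$ and to view measures as distributions. We set $\bar f:=\langle f,1\rangle$. Let $E_u^*$ and $E_s^*$ be the annihilators of $\R X\oplus E_u$ and $\R X\oplus E_s$, where $E_u$ and $E_s$ are the unstable and stable bundles.

We recall the following from \cite{FS11,DZ16}. For $r\geq n$ large there is a Sobolev space $\mc{H}$ of variable order, whose order is $-r$ in a conic neighbourhood of $E_u^*$ and $+r$ in a conic neighbourhood of $E_s^*$. Its dual $\mc{H}^*$ has the opposite order. The operators $e^{-tX}$, $t\geq0$, form a strongly continuous semigroup on $\mc{H}$, and
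\[
R(z):=\int_0^\infty e^{-zt}e^{-tX}dt:\mc{H}\to\mc{H}
\]
extends meromorphically to $\{\Re z>-1\}$. As the flow preserves the Liouville measure and is ergodic, there is no pole in $\{\Re z>0\}$, and near $0$
\begin{equation}\label{eq:laurent}
R(z)=z^{-1}\Pi_0+R_0+\mc{O}(z),\qquad\Pi_0u=\langle u,1\rangle1 .
\end{equation}
Smooth functions act on $\mc{H}$ by multiplication. By the closed graph theorem, $\|fu\|_{\mc{H}}\leq C\|f\|_{C^N}\|u\|_{\mc{H}}$ for $N$ large.

\section{Symmetric tensors and the normal operator}

A symmetric $2$-tensor is \emph{solenoidal} if its $g_0$-divergence vanishes. The following gauge is standard \cite{CDS00,GL19}.

\begin{lemma}\label{lem:gauge}
Let $m\geq2$ and $\delta'>0$. If the smooth metric $g$ is close enough to $g_0$ in $C^{m+1}$, there is a diffeomorphism $\psi$, $\delta'$-close to the identity in $C^1$, such that $h=\psi^*g-g_0$ is solenoidal and $\|h\|_{C^m}\leq\delta'$.
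\end{lemma}

The diffeomorphism is smooth, since it solves an elliptic system with smooth coefficients.

Guillarmou's operator \cite{Gui17} is $\Pi:=R_0+R_0^*$, where $R_0^*$ is the transpose. It is symmetric and non-negative on smooth real functions, and $\Pi X=0$. The number $\langle\Pi f,f\rangle=2\langle R_0f,f\rangle$ is the variance of $f$ along the flow. Set
\[
\mc{Q}(f):=\langle\Pi f,f\rangle+\bar f^2,\qquad\text{so that}\qquad\mc{Q}(f+Xu)=\mc{Q}(f).
\]
The quantity $\mc{Q}(\pi_2^*h)$ is the quadratic form of the normal operator on $2$-tensors. This operator is elliptic of order $-1$ on solenoidal tensors, and injective on them in negative curvature by \cite{CS98}. We use these facts in the following form, proved in \cite[\S2]{GKL22}.

\begin{proposition}\label{prop:coercive}
There is $C>0$ such that $\|h\|^2_{H^{-1/2}}\leq C\mc{Q}(\pi_2^*h)$ for all smooth real solenoidal $2$-tensors $h$.
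\end{proposition}

\section{Local rigidity from one signal}

In this section $(g_0,x,y)$ is separated. We keep the notation \eqref{eq:pert}, with $N\geq k$ fixed and large, and set $\eps:=\|\nu^g_{x',y'}-\nu^{g_0}_{x,y}\|_*$.

\subsection{Key estimate}

\begin{proposition}\label{prop:key}
There are $C,\mu,\rho_0>0$ such that the following holds. Suppose that $h$ is solenoidal, that $\rho\leq\rho_0$, and that
\begin{equation}\label{eq:hyp}
\eps^\alpha\leq\rho\qquad\text{or}\qquad\mc{L}(g,x',y')\subset\mc{L}(g_0,x,y).
\end{equation}
Then
\[
\|h\|_{H^{-1/2}}\leq C\rho^{1+\mu},\qquad|\xi|+|\zeta|\leq C(\rho^2+\|h\|_{C^0}).
\]
\end{proposition}

Choose a smooth $1$-form $p$, depending linearly on $(\xi,\zeta)$, with $p_x=\langle\xi,\cdot\rangle$ and $p_y=\langle\zeta,\cdot\rangle$. Put
\begin{equation}\label{eq:f}
f:=\tfrac12\pi_2^*h+X\pi_1^*p.
\end{equation}
Then $\|f\|_{C^N}\leq C\rho$, and $\int_\gamma f$ is the linear term in Lemma \ref{lem:taylor}. The proposition follows from two lemmas. The first says that $\int_\gamma f$ is quadratically small up to an exponential weight. The second removes the weight.

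\begin{lemma}\label{lem:weighted}
There are $C,\beta>0$ such that, if $\rho$ is small and \eqref{eq:hyp} holds, then $|\int_\gamma f|\leq C\rho^2e^{\beta\ell_\gamma}$ for every arc $\gamma$.
\end{lemma}

\begin{lemma}\label{lem:interp}
For every $\beta>0$ there are $C,\mu>0$ such that the following holds. If $f\in C^\infty(SM,\R)$ and $\eta\in(0,1]$ satisfy $\|f\|_{C^N}\leq1$ and $|\int_\gamma f|\leq\eta e^{\beta\ell_\gamma}$ for all arcs, then $\mc{Q}(f)\leq C\eta^{2\mu}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We may assume $\rho>0$. Apply Lemma \ref{lem:interp} to $f/(C\rho)$, with $f$ given by \eqref{eq:f} and $\eta=\rho$. This gives $\mc{Q}(\pi_2^*h)=4\mc{Q}(f)\leq C\rho^{2+2\mu}$, and Proposition \ref{prop:coercive} gives the first estimate.

By \eqref{eq:span}, we can fix $2n$ arcs whose vectors $(-v_\gamma,v^+_\gamma)$ form a basis. For these arcs, Lemma \ref{lem:weighted} gives $|\langle\zeta,v^+_\gamma\rangle-\langle\xi,v_\gamma\rangle|\leq C(\rho^2+\|h\|_{C^0})$. This is the second estimate.
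\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weighted}]
By Lemma \ref{lem:taylor}, it is enough to prove
\begin{equation}\label{eq:marked}
|\ell'_\gamma-\ell_\gamma|\leq Ce^{C\ell_\gamma}\rho^2.
\end{equation}
By \eqref{eq:hyp} and Lemma \ref{lem:wave}, there is $\ell^*\in\mc{L}(g_0,x,y)$ with $|\ell'_\gamma-\ell^*|\leq Ce^{C\ell_\gamma}\rho^2$. If $\ell^*=\ell_\gamma$, this is \eqref{eq:marked}. Otherwise, \eqref{eq:sep} gives
\[
B^{-1}e^{-B\ell_\gamma}\leq|\ell_\gamma-\ell^*|\leq C\rho\ell_\gamma+Ce^{C\ell_\gamma}\rho^2,
\]
so that $1\leq Ce^{C\ell_\gamma}\rho$. Multiplying this by the bound $|\ell'_\gamma-\ell_\gamma|\leq C\rho\ell_\gamma$, we get \eqref{eq:marked} again.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:interp}]
\emph{Step 1: source and receiver.} Let $t_0>0$ be large, and let $0\leq\chi\in C_c^\infty((t_0,t_0+1))$ have integral $1$. Let $\sigma_x,\sigma_y$ be the uniform probability measures on $S_xM$ and $S_yM$. Write $F_t:=\int_0^tf\circ\varphi_s\,ds$ and $F_t^-:=\int_0^tf\circ\varphi_{-s}\,ds$. For $i=0,1,2$, define the measures
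\[
a_i:=\int\chi(t)\,(\varphi_t)_*\big(F_t^i\,\sigma_x\big)\,dt,\qquad b_i:=\int\chi(t)\,(\varphi_{-t})_*\big((F_t^-)^i\,\sigma_y\big)\,dt .
\]
Each $a_i$ is a smooth compactly supported density on the immersed $n$-dimensional submanifold $L_+$ swept out by $\varphi_t(S_xM)$, $t\in(t_0,t_0+1)$. The fibre $S_xM$ is transverse to $\R X\oplus E_s$, so $TL_+$ tends uniformly to $\R X\oplus E_u$ as $t_0\to\infty$.

We fix $t_0$ so large that the conormal bundle of $L_+$ lies in the region where $\mc{H}$ has order $-r$. Measures belong to $H^{-n}$, hence $a_i\in\mc{H}$. In the same way $b_i$ is carried by a submanifold $L_-$ and belongs to $\mc{H}^*$. By the closed graph theorem, their norms are controlled by finitely many derivatives of the densities. Thus $\|a_i\|_{\mc{H}}+\|b_i\|_{\mc{H}^*}\leq C$ if $N$ is large. Note that $\langle a_0,1\rangle=\langle1,b_0\rangle=1$.

\smallskip
\emph{Step 2: the damped bound.} For $t\geq0$, set
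\[
G(t):=\sum_{i+j+l=2}\frac{2}{i!\,j!\,l!}\big\langle e^{-tX}(F_t^j\,a_i),b_l\big\rangle .
\]
There are no conjugate points, so $\varphi_t(L_+)$ and $L_-$ are transverse. They meet along pieces of arcs whose lengths have the form $t_1+t+t_2$ with $t_1,t_2\in(t_0,t_0+1)$. The pairings above are therefore the integrals of the products of the two densities over this intersection. Indeed, mollification converges both in $\mc{H}$ and in the space of distributions with wavefront set in a given closed cone.

The product of $e^{-tX}a_0$ and $b_0$ is a positive measure. Let $m_\gamma(t)\geq0$ be the mass it gives to the arc $\gamma$. The three weights in $G(t)$ are the integrals of $f$ over the consecutive parts of $\gamma$ of lengths $t_1$, $t$ and $t_2$. By the multinomial formula,
\[
G(t)=\sum_\gamma m_\gamma(t)\Big(\int_\gamma f\Big)^2,\qquad\sum_\gamma m_\gamma(t)=\langle e^{-tX}a_0,b_0\rangle\leq Ce^{Ct}.
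\]
Only arcs with $\ell_\gamma\leq t+2t_0+2$ contribute, so $0\leq G(t)\leq C\eta^2e^{(C+2\beta)t}$. Hence there is $\beta_1>0$ such that
\begin{equation}\label{eq:right}
Z(z):=\int_0^\infty e^{-zt}G(t)\,dt\qquad\text{satisfies}\qquad|Z(z)|\leq C\eta^2\quad\text{for }\Re z\geq\beta_1 .
\end{equation}

\smallskip
\emph{Step 3: the a priori bound.} We have $e^{-tX}(F_tu)=\int_0^te^{-(t-s)X}fe^{-sX}u\,ds$, and similarly for $F_t^2$. The Laplace transform of $e^{-tX}(F_t^ju)$ is thus $j!\,R(z)(fR(z))^ju$, and
\begin{equation}\label{eq:Z}
Z(z)=\sum_{i+j+l=2}\frac2{i!\,l!}\big\langle R(z)(fR(z))^ja_i,b_l\big\rangle .
\end{equation}
By \S\ref{ss:res}, there is a bounded connected neighbourhood $D$ of the segment $[0,\beta_1+1]$, independent of $f$, on which $z^3Z(z)$ is holomorphic and bounded by $C$.

Insert \eqref{eq:laurent} in \eqref{eq:Z} and use $\Pi_0f\Pi_0=\bar f\,\Pi_0$. We find
\begin{equation}\label{eq:polar}
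z^3Z(z)=2\bar f^2+z\big(2\langle R_0f,f\rangle+\mc{O}(|\bar f|)\big)+\mc{O}(z^2).
\end{equation}
The term $2\langle R_0f,f\rangle$ comes from $\Pi_0fR_0f\Pi_0$. Every other contribution to the coefficient of $z$ contains $\Pi_0f\Pi_0$.

\smallskip
\emph{Step 4: interpolation.} The function $z^3Z(z)$ is bounded by $C$ on $D$, and by $C\eta^2$ on a fixed disc contained in $D\cap\{\Re z>\beta_1\}$. Apply Hadamard's three circle theorem along a finite chain of discs in $D$. This gives $\mu>0$ such that $|z^3Z(z)|\leq C\eta^{4\mu}$ on a fixed disc centred at $0$. By Cauchy's estimates and \eqref{eq:polar}, we get first $|\bar f|\leq C\eta^{2\mu}$ and then $\langle\Pi f,f\rangle\leq C\eta^{2\mu}$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\mu$ be given by Proposition \ref{prop:key}. Choose $m>N+n$ so large that $\theta:=(N+n+\frac12)/(m+\frac12)$ satisfies
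\[
\kappa:=(1+\mu)(1-\theta)>1,
\]
and let $N':=m+1$. Take $\psi$ from Lemma \ref{lem:gauge} and replace $(g,x',y')$ by $(\psi^*g,\psi^{-1}x',\psi^{-1}y')$. This changes neither the signal nor the lengths. Now $h$ is solenoidal, $\|h\|_{C^m}\leq1$, and $\rho$ is as small as we wish if $\delta$ is small.

Assume \eqref{eq:hyp}. Sobolev embedding, interpolation and Proposition \ref{prop:key} give
\[
\|h\|_{C^N}\leq C\|h\|_{H^{N+n}}\leq C\|h\|_{H^{-1/2}}^{1-\theta}\|h\|_{H^m}^\theta\leq C\rho^\kappa .
\]
Together with the second estimate of Proposition \ref{prop:key}, this yields $\rho\leq C(\rho^\kappa+\rho^2)$. For $\delta$ small it follows that $\rho=0$, which proves the last assertion. If \eqref{eq:hyp} fails, then $\rho<\eps^\alpha$. In both cases $\rho\leq\eps^\alpha$.
\end{proof}

\begin{corollary}\label{cor:countable}
Let $(g_0,x,y)$ be separated. Up to isometry, there are at most countably many negatively curved manifolds with two marked points whose signal is $\nu^{g_0}_{x,y}$.
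\end{corollary}

\begin{proof}
Let $(M',g',x',y')$ have this signal. By Lemma \ref{lem:wave} it has the same set of lengths, so it is separated. Theorem \ref{thm:local}, applied at $(g',x',y')$, shows that all nearby solutions on $M'$ are isometric to it. The space of triples $(g',x',y')$ on $M'$ is second countable, and there are countably many closed manifolds $M'$ up to diffeomorphism.
\end{proof}

\section{Three sensors, proof of the main results}

We now fix a negatively curved manifold $(M,g)$. A triple $\bx=(x_1,x_2,x_3)$ is \emph{good} if $(g,x_i,x_j)$ is separated for all $i<j$. By Lemma \ref{lem:sep}, good triples form a Borel set of full measure. A \emph{rival} of $\bx$ is a negatively curved $(M',g',\bx')$ which satisfies \eqref{eq:same} and is not isometric to $(M,g,\bx)$. It has the same dimension as $M$, by Lemma \ref{lem:wave}.

Let $\mc{G}$ be the set of good triples without a rival. In \S\ref{ss:freeze} and \S\ref{ss:transplant}, we assume for a contradiction that its complement is not a null set.

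\subsection{Fixing the rival}\label{ss:freeze}

\begin{lemma}\label{lem:freeze}
There are a single manifold $(M',g')$ and a set of good triples of positive measure, each of which has a rival of the form $(M',g',\bx')$.
\end{lemma}

\begin{proof}
Fix a closed manifold $M'$. The pairs $(g',\bx')$, with $g'$ a negatively curved metric on $M'$, form a Polish space for the smooth topology. Condition \eqref{eq:same} is closed in $(\bx,g',\bx')$, by continuity of the heat kernel. The existence of an isometry is also a closed condition, by the Arzel\`a--Ascoli and Myers--Steenrod theorems. Hence the set of $(\bx,g',\bx')$ such that $\bx$ is good and $(M',g',\bx')$ is a rival of $\bx$ is Borel.

Its projection to $M^3$ is analytic, hence measurable, and the Jankov--von Neumann theorem provides a measurable section over it \cite[Theorems 21.10 and 18.1]{Kec95}. There are countably many $M'$, so one of these projections has positive measure. By Lusin's theorem, there is a compact set $K$ of good triples, of positive measure, with a continuous choice of rivals $(g'_{\bx},\bx')$ on this $M'$.

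Write $\bx\sim\by$ if $g'_{\bx}$ and $g'_{\by}$ are isometric. This is a closed equivalence relation on $K$. Call \emph{$i$-line} a subset of $M^3$ on which only the $i$-th coordinate varies. Along an $i$-line, the signal between the two other points is constant. By Corollary \ref{cor:countable}, each $i$-line meets only countably many equivalence classes.

For a Borel set $S\subset K$, let $S^{(i)}$ be the set of $\bx\in S$ whose class meets $S$ in a subset of positive measure of the $i$-line through $\bx$. This is a Borel set. On each $i$-line, $S\setminus S^{(i)}$ is a countable union of null sets, so $S^{(i)}$ has full measure in $S$. We can therefore pick $\bx\in((K^{(3)})^{(2)})^{(1)}$.

Starting from $\bx$, we may move the first coordinate in a set of positive measure, then the second, then the third, while staying in the class of $\bx$. By Fubini's theorem, this class has positive measure.
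\end{proof}

From now on $(M',g')$ is fixed.

\begin{lemma}\label{lem:smooth}
There are a Borel set $A\subset M^3$ of positive measure and, for $i<j$, smooth maps $\Psi_{ij}$ from an open subset of $M\times M$ to $M'\times M'$, with the following properties.
\begin{enumerate}
\item Each $\bx\in A$ has a rival $(M',g',\bx')$ with $(x_i',x_j')=\Psi_{ij}(x_i,x_j)$ for all $i<j$.
\item Each $\ba\in A$ is a density point of $A$.
\item At each $\ba\in A$, the Taylor series of $\Psi_{ij}$ at $(a_i,a_j)$ is $\Phi_i\times\Phi_j$, where $\Phi_1,\Phi_2,\Phi_3$ are invertible formal power series at $a_1,a_2,a_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally off the diagonal, the lengths of the arcs form a countable family of smooth functions of the two endpoints. By \eqref{eq:span}, near any pair of distinct points some $2n$ of these functions form a chart.

Let $(x,y)$ in $M$ and $(x',y')$ in $M'$ be pairs of distinct points with the same signal. Choose such a chart $(\ell'_1,\dots,\ell'_{2n})$ near $(x',y')$. By Lemma \ref{lem:wave}, there are length functions $\ell_1,\dots,\ell_{2n}$ near $(x,y)$ with $\ell_l(x,y)=\ell'_l(x',y')$. Thus $(x',y')=\Psi(x,y)$, where
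\[
\Psi:=(\ell'_1,\dots,\ell'_{2n})^{-1}\circ(\ell_1,\dots,\ell_{2n}).
\]
Using countable bases of open sets, we see that $\Psi$ can be taken in a fixed countable family of smooth maps. By symmetry, $(x,y)=\Psi'(x',y')$ with $\Psi'$ in another such family.

Apply this to the three pairs of a triple and of its rival. For each choice of maps $\Psi_{ij},\Psi'_{ij}$, consider the set of $\bx$ for which (1) holds and $\Psi'_{ij}\Psi_{ij}(x_i,x_j)=(x_i,x_j)$ for all $i<j$. These countably many sets are Borel, and they cover the set given by Lemma \ref{lem:freeze}. One of them has positive measure. Let $A$ consist of those of its points that are density points. Then (1) and (2) hold.

A smooth function that vanishes on $A$ vanishes to infinite order at every density point. Indeed, a first non-zero Taylor term would keep it non-zero on an open cone near that point. So smooth identities valid on $A$ hold for Taylor series at $\ba\in A$. On $A$, the point $x_1'$ is given both by $\Psi_{12}$, as a function of $(x_1,x_2)$, and by $\Psi_{13}$, as a function of $(x_1,x_3)$. Its Taylor series $\Phi_1$ therefore involves only $x_1$. The same applies to $x_2'$ and $x_3'$. Invertibility follows from $\Psi'_{ij}\Psi_{ij}=\mathrm{id}$.
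\end{proof}

\subsection{Transplantation}\label{ss:transplant}

Fix $\ba\in A$, with rival $(M',g',\ba')$. We denote by $j_i$ the map sending a function on $M$ to its Taylor series at $a_i$. We denote by $j_i'$ the map sending a function on $M'$ to its Taylor series at $a_i'$, composed with $\Phi_i$.

\begin{lemma}\label{lem:U}
There is a unitary map $\mc{U}:L^2(M)\to L^2(M')$ such that $\mc{U}\Delta_g=\Delta_{g'}\mc{U}$ and $j_i'\,\mc{U}u=j_iu$ for all $u\in C^\infty(M)$ and $i=1,2,3$. It is determined by $a_2$, $a_2'$ and $\Phi_2$.
\end{lemma}

\begin{proof}
Fix $\la\geq0$. Let $E$ and $E'$ be the real eigenspaces of $\Delta_g$ and $\Delta_{g'}$ for $\la^2$, possibly zero, and let $P\in E\otimes E$, $P'\in E'\otimes E'$ be the kernels of the orthogonal projections on them. By \eqref{eq:same}, $P(x_i,x_l)=P'(\Psi_{il}(x_i,x_l))$ on $A$ for $i<l$. Passing to Taylor series at $\ba$,
\[
(j_i\otimes j_l)P=(j_i'\otimes j_l')P',\qquad i\neq l.
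\]
By strong unique continuation for elliptic equations and the invertibility of $\Phi_i$, the maps $j_i|_E$ and $j_i'|_{E'}$ are injective. Comparing the ranges of the two tensors, we get $j_i(E)=j_i'(E')$. Thus $T_i:=(j_i')^{-1}j_i:E\to E'$ is an isomorphism, and the identity reads
\[
T_iT_l^{\top}=\mathrm{Id},\qquad i\neq l.
\]
The cases $(1,2)$ and $(1,3)$ give $T_2=T_3$. The case $(2,3)$ then shows that $T_2$ is orthogonal, and so $T_1=T_2=T_3$.

Let $\mc{U}$ be the direct sum over $\la$ of the maps $T_2$. It is unitary and intertwines the Laplacians, so it is an isomorphism $C^\infty(M)\to C^\infty(M')$. The identity $j_i'\mc{U}=j_i$ extends to smooth functions, since their eigenfunction expansions converge in $C^\infty$.
\end{proof}

The next lemma replaces the controllability step of the boundary control method \cite{BK92}. It uses two unique continuation theorems for a smooth solution $u$ of $(\partial_t^2+\Delta_{g'})u=0$ on $\R\times M'$.
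\begin{itemize}
\item If $u$ vanishes to infinite order on $(-r,r)\times\{a'\}$, then it vanishes in a neighbourhood of this segment (Lebeau \cite{Leb99}; see also \cite{Ves17}).
\item If $u$ vanishes in a neighbourhood of this segment, then $u(0,\cdot)=0$ on the ball $B(a',r)$ (Tataru \cite{Tat95}; see also \cite{KKL01}).
\end{itemize}

\begin{lemma}\label{lem:balls}
For $i=1,2,3$, the map $\mc{U}$ conjugates multiplication by $d_g(a_i,\cdot)$ to multiplication by $d_{g'}(a_i',\cdot)$.
\end{lemma}

\begin{proof}
Let $u\in C^\infty(M)$ vanish on $B(a_i,r)$. By finite speed of propagation, $j_i\cos(t\sqrt{\Delta_g})u=0$ for $|t|<r$. By Lemma \ref{lem:U}, the wave $\cos(t\sqrt{\Delta_{g'}})\,\mc{U}u$ vanishes to infinite order on $(-r,r)\times\{a_i'\}$. Hence $\mc{U}u=0$ on $B(a_i',r)$. The converse holds by the same argument.

Metric spheres are null sets, so such functions $u$ are dense in $L^2(M\setminus B(a_i,r))$. Therefore $\mc{U}$ maps this space onto $L^2(M'\setminus B(a_i',r))$ for every $r$. These are the spectral subspaces of the two multiplication operators.
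\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the complement of $\mc{G}$ is not null, and let $A$ be as in Lemma \ref{lem:smooth}. Choose $(a_2,a_3)$ such that $A_1:=\{a_1:(a_1,a_2,a_3)\in A\}$ has positive measure. The point $a_2'$ and the series $\Phi_2$ are read off from $\Psi_{23}$ at $(a_2,a_3)$, so they do not depend on $a_1\in A_1$. Hence neither does $\mc{U}$. The map $a_1\mapsto a_1'$ is given by $\Psi_{12}(\cdot,a_2)$ and has invertible differential on $A_1$. Its image $A_1'$ thus has positive measure too.

The functions $d_g(a,\cdot)$, $a\in A_1$, separate the points of $M$. Indeed, suppose that $d_g(\cdot,p)=d_g(\cdot,q)$ on $A_1$. Take a density point of $A_1$ which differs from $p,q$ and lies outside their cut loci. At this point the two functions have the same value and the same gradient, so $p=q$. The same holds for $A_1'$ in $M'$.

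By Lemma \ref{lem:balls} and the Stone--Weierstrass theorem, conjugation by $\mc{U}$ is an isomorphism from the algebra $C(M)$ onto $C(M')$. There is therefore a homeomorphism $\psi:M\to M'$ such that
\[
\mc{U}\big((f\circ\psi)u\big)=f\,\mc{U}u,\qquad f\in C(M'),\ u\in L^2(M).
\]
Since $\mc{U}1$ is a non-zero constant $c$, we get $f\circ\psi=c\,\mc{U}^{-1}f$. Pull-back by $\psi$ thus maps $C^\infty(M')$ onto $C^\infty(M)$ and intertwines the Laplacians. It follows that $\psi$ is a smooth isometry.

Finally, Lemma \ref{lem:balls} gives $d_{g'}(a_i',\psi(\cdot))=d_g(a_i,\cdot)$, so $\psi(a_i)=a_i'$ for $i=1,2,3$ and any $a_1\in A_1$. This contradicts the fact that $(M',g',\ba')$ is a rival of $\ba$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
If the statement fails, there are $(M_m,g_m)\in\mc{K}$ and triples $\bx_m$, with errors $\eps_m\to0$, for which the conclusion is false. By the Cheeger--Gromov compactness theorem, after extracting a subsequence and applying diffeomorphisms, we may assume that $M_m=M_\infty$ is fixed and that $(g_m,\bx_m)\to(g_\infty,\bx_\infty)$ smoothly. The metric $g_\infty$ is negatively curved.

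Testing the signals against $e^{-t\la^2}$ and using the continuity of the heat kernel, we see that $(M_\infty,g_\infty,\bx_\infty)$ satisfies \eqref{eq:same}. Since $\bx\in\mc{G}$, it is isometric to $(M,g,\bx)$. For $m$ large, Theorem \ref{thm:local} applies at the separated triple $(g,x_1,x_2)$. It gives $\|\psi_m^*g_m-g\|_{C^k}\leq\eps_m^\alpha$ for some diffeomorphism $\psi_m$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Uniformly on $\mc{K}\cup\{(M,g)\}$, we have $1+\la_j\geq cj^{1/n}$ and $\|\phi_j\|_{L^\infty}\leq C(1+\la_j)^{n/2}$. Test the difference of two signals against a function $f$ as in the definition of $\|\cdot\|_*$. The $j$-th term is $\mc{O}(\eps j^{-3})$ for $j\leq1/\eps$, and $\mc{O}(j^{-3})$ for $j>1/\eps$. The signals therefore differ by $\mc{O}(\eps)$, and Theorem \ref{thm:stab} applies.
\end{proof}

\end{document}
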